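\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newenvironment{Proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def \C {\mathbb{C}}
\def \Z {\mathbb{Z}}
\def \A {\mathcal{A}}
\def \cH {\mathcal{H}}
\def \ML {\mathcal{ML}}
\def \Ext {\mathrm{Ext}}
\def \eps {\varepsilon}

\begin{document}
\title{Braid Groups Have The Haagerup Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every braid group has the Haagerup property, that is, it acts properly by affine isometries on a Hilbert space. The same holds for the mapping class groups of punctured spheres and of the closed surface of genus two, and for $\mathrm{Aut}(F_2)$. The proof uses a family of unitary representations spanned by simple arcs, modelled on the complementary series of the Quantum Lorentz Group at $q=0$. These representations approach the trivial one, and we show that a finite product of their matrix coefficients vanishes at infinity.
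\end{abstract}
\centerline{\textit{2020 Mathematics Subject Classification}: 20F36, 57K20, 22D55, 20G42}

\section*{Introduction}

This article proves that the braid groups have the Haagerup property, by means of unitary representations suggested by the Quantum Lorentz Group.

The Quantum Lorentz Group of Podle\'s and Woronowicz \cite{PW} is the quantum double of $SU_q(2)$, where $0<q<1$. Pusz classified its irreducible unitary representations \cite{P}, and Buffenoir and Roche computed the action of its $R$-matrix on the principal series \cite{BR}. In \cite{FM}, Faria Martins asked what these infinite dimensional representations can contribute to knot theory. He noted that they give unitary representations of the braid groups $B_n$. He also showed that the partial traces of the braid operators converge as formal power series, and that these series are determined by the coloured Jones polynomial. Thus the perturbative traces contain the same information as the finite dimensional theory. We shall look instead at matrix coefficients. Here an infinite dimensional unitary representation can do something that is impossible in finite dimension: its coefficients can tend to zero at infinity.

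A countable group has the Haagerup property, or is a-T-menable, if the constant function $1$ is a pointwise limit of positive definite functions that vanish at infinity. Free groups have it \cite{Ha}, and it follows that $B_3$ does. Whether $B_n$ has it for $n\geq 4$ is a long-standing question, see \cite{CCJJV}, chapter 7, and \cite{GJV}, section 9.1. The pure braid groups are iterated extensions of free groups, but the property does not pass to extensions, as $\Z^2\rtimes SL(2,\Z)$ shows. The other usual source of examples is cubulation, and Haettel proved that $B_n$ is not virtually cocompactly cubulated when $n\geq 4$ \cite{Hae}. Dru\c{t}u and Mackay constructed proper affine actions of mapping class groups on $\ell^1$, which are uniformly Lipschitz rather than isometric \cite{DM}. An approach to the question through categorical actions is proposed in \cite{Q}.

Our main result, theorem \ref{main}, is that $B_n$ has the Haagerup property for every $n$, as does the mapping class group of every punctured sphere. It follows that so do the mapping class group in genus two, $\mathrm{Aut}(F_2)$, and the Artin groups of types $B$, $\tilde A$ and $\tilde C$.

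The representations are elementary. Choose two punctures and consider the vector space spanned by the simple arcs which join them. For $0<t<1$ we give it an invariant inner product, in which the arcs are unit vectors and moving an arc across a puncture costs a factor of $t$. Three punctures are kept rigid. As $t\to 1$ the others become invisible, and all the arcs merge into one invariant vector. For a single movable puncture this is the deformation of Pytlik and Szwarc for a tree \cite{PS,V}; see \cite{GH} for its extension to cube complexes. The closest earlier construction for mapping class groups is that of Costantino and Martelli \cite{CM}, who use quantum $6j$-symbols to join the permutation representation on multicurves to the representation on the $SU(2)$ character variety. The idea of using the complementary series to approach the trivial representation comes from \cite{DFY} and \cite{PV}, where it gives the Haagerup property for the Quantum Lorentz Group itself and for the Temperley--Lieb--Jones categories.

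Most of the work lies in showing that the matrix coefficients decay, however close $t$ is to $1$. We attach an orthonormal basis to each pants decomposition, and show that the changes of basis have exponentially small entries away from the diagonal. Consequently the inner product of two distant arcs is carried, up to an error $e^{-cK}$, by arcs of complexity at most $K$ at intermediate points of a Teichm\"uller geodesic. On the other hand there are only polynomially many simple arcs of complexity $K$, as in \cite{BS}, and this makes them linearly independent with polynomial constants. The exponential beats the polynomial, and the inner product is forced to vanish in the limit. The complexity has to be measured in a suitable subsurface, which we find with the help of a theorem of Rafi \cite{R1}.

The Quantum Lorentz Group serves only to suggest the construction, in the way explained in \ref{heuristics}, and none of the proofs depends on it. We do not obtain a rate of decay, and the method says nothing about mapping class groups of genus three or more.

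\tableofcontents

\section{Preliminaries}

\subsection{The Haagerup Property}\label{haagerup}

We refer to \cite{CCJJV} for the following facts. A countable group has the Haagerup property if and only if it has a metrically proper action by affine isometries on a Hilbert space. The class of such groups contains $\Z$. It is closed under passing to subgroups, finite direct products, increasing unions, overgroups of finite index and extensions with finite kernel. Recall also that a product of positive definite functions is positive definite.

\subsection{Curves and Laminations}\label{curves}

Let $S$ be a sphere with $N\geq 4$ punctures and let $G$ be its pure mapping class group. Fix a complete hyperbolic structure $X_0$ of finite area on $S$. A \emph{curve} is an essential simple closed curve, up to isotopy. We write $\ML$ for the space of compactly supported measured laminations, $|\lambda|$ for the length of $\lambda$ on $X_0$, and $i(\cdot,\cdot)$ for the geometric intersection number. If $P$ is a finite set of curves then $i(\lambda,P)=\sum_{\delta\in P}i(\lambda,\delta)$. The letters $C$ and $c$ denote positive constants, which may change from line to line, and $a\asymp b$ means $ca\leq b\leq Ca$.

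We use the following standard facts, see \cite{FLP,PH,FaM}.
\begin{enumerate}
\item The functions $i$ and $|\cdot|$ are continuous and homogeneous, the sets $\{|\lambda|\leq R\}$ are compact, and weighted curves are dense in $\ML$. A lamination is determined by its intersection numbers with a certain finite set of curves.
\item A pants decomposition $P$ gives Dehn--Thurston coordinates $m_\delta=i(\lambda,\delta)$ and $\tau_\delta$, for $\delta\in P$. They are integers on multicurves, and $|\lambda|\asymp\sum_\delta(m_\delta+|\tau_\delta|)$. The Dehn twist along $\delta$ changes $\tau_\delta$ by $\pm m_\delta$. There are finitely many $G$-orbits of pants decompositions.
\item Every point $X$ of Teichm\"uller space has a pants decomposition of bounded hyperbolic length (Bers). Bounded hyperbolic length implies bounded extremal length, and if the first tends to zero so does the second \cite{Ma}. Also, see \cite{Mi},
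\begin{equation}\label{minsky}
i(\lambda,\lambda')^2\leq \Ext_X(\lambda)\,\Ext_X(\lambda').
\end{equation}
\item Over a Teichm\"uller distance $s$, hyperbolic lengths change by a factor of at most $e^{2s}$ (Wolpert).
\end{enumerate}
If $\mu$ is a simple arc joining two different punctures, the boundary $\hat\mu$ of a neighbourhood of it is a curve, and $i(\hat\mu,\lambda)=2i(\mu,\lambda)$. The arc is determined by $\hat\mu$ and its endpoints. Statements about laminations will be applied to arcs through $\hat\mu$.

The next lemma is a version for pants decompositions of the simplification of triangulations in \cite{Be}.

\begin{Lemma}\label{halving}
There exist a constant $C$ and a finite set $\mathcal F$ of pairs of pants decompositions with the following property. Given a curve $\gamma$ and a pants decomposition $P$ not containing it, there are a pants decomposition $P'$ and a $g\in G$ such that
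$$(gP,gP')\in\mathcal F,\qquad |g\gamma|\leq C\,i(\gamma,P),\qquad i(\gamma,P')\leq \tfrac12\, i(\gamma,P).$$
\end{Lemma}
\begin{Proof}
We may take $P$ from a finite list. After Dehn twists along $P$ we have $|\tau_\delta(\gamma)|\leq m_\delta(\gamma)$ for all $\delta\in P$. Then $\gamma/i(\gamma,P)$ lies in a compact set of non zero laminations which depends only on $P$. Any $\lambda$ in this set has arbitrarily small extremal length far along a suitable Teichm\"uller ray. By Bers' theorem and (\ref{minsky}), there is therefore a $P'$ with $i(\lambda,P')<1/2$. This is an open condition on $\lambda$, so finitely many $P'$ suffice.
\end{Proof}

The following lemma is where we use that $S$ is planar.

\begin{Lemma}\label{far}
If $i(\lambda,\lambda')=1$, there are two different punctures such that every simple arc $\mu$ joining them has $i(\mu,\lambda)+i(\mu,\lambda')\geq 1/N$.
\end{Lemma}
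\begin{Proof}
Otherwise, join one puncture to each of the others by a geodesic arc which violates the inequality. The union $Z$ of these arcs and the punctures is connected, so it cuts $S$ into simply connected convex polygons. It cuts $\lambda$ and $\lambda'$ into families of segments of total transverse measure less than $1$ each. Two such segments cross at most once. Hence $i(\lambda,\lambda')<1$.
\end{Proof}

\subsubsection{Restriction to a Subsurface}\label{subsurface}

Let $P$ be a pants decomposition. Cut $S$ along some of the curves of $P$, and let $Y$ be a disjoint union of some of the resulting pieces, none of them a pair of pants. We call $Y$ a \emph{subsurface adapted to} $P$. Let $P_Y$ be the set of curves of $P$ interior to $Y$, and put $Q=P\setminus P_Y$. Fix a finite set $\mathcal C$ of curves interior to $Y$ which fills each component, and define
$$|\lambda|_Y=i(\lambda,\mathcal C).$$

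The restriction $\lambda|_Y$ is a lamination which may contain arcs, whose ends are free to slide along $\partial Y$. Closed leaves parallel to $\partial Y$ are discarded. It is parametrised by the \emph{$Y$-coordinates} of $\lambda$, namely $m_\delta$ for $\delta$ in $P_Y$ or in $\partial Y$, and $\tau_\delta$ for $\delta\in P_Y$. Its double $\widetilde\lambda$ is a measured lamination on the double $\widetilde Y$ of $Y$, and depends continuously and homogeneously on these coordinates. By compactness, the size of the $Y$-coordinates, the length of $\widetilde\lambda$ and $|\lambda|_Y$ are all comparable.

Let $\ML(Y)$ be the space of measured laminations in the interior of $Y$. A pair $\lambda^+,\lambda^-\in\ML(Y)$ \emph{binds} if $i(\nu,\lambda^+)+i(\nu,\lambda^-)>0$ for every non zero $\nu\in\ML(Y)$. Such a pair has positive intersection number, and it meets every essential arc of $Y$. By compactness again,
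\begin{equation}\label{bind}
i(\nu,\lambda^+)+i(\nu,\lambda^-)\asymp|\nu|_Y,\qquad \nu\in\ML,
\end{equation}
uniformly over any compact set of binding pairs.

\begin{Lemma}\label{restrict}
Suppose $\lambda_k\in\ML$ and $\lambda_k|_Y\to\lambda\in\ML(Y)$. There is a sequence $\eps_k\to0$ such that $i(\nu,\lambda_k)\geq i(\nu,\lambda)-\eps_k|\nu|_Y$ for all $\nu\in\ML$.
\end{Lemma}
\begin{Proof}
We have $2i(\nu,\lambda_k)\geq i(\widetilde\nu,\widetilde\lambda_k)$ and $2i(\nu,\lambda)=i(\widetilde\nu,\widetilde\lambda)$. Now use homogeneity, and the uniform continuity of the intersection number on compact sets of laminations of $\widetilde Y$.
\end{Proof}

\subsection{Limits of Teichm\"uller Geodesics}

The flat length of a curve for a quadratic differential is comparable with the sum of its intersection numbers with the horizontal and vertical foliations. We can therefore state Rafi's theorem as follows, see \cite{R1} and section 3 of \cite{R2}.

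\begin{Theorem}[Rafi]\label{rafi}
Let $\eps>0$ be small. Cut a hyperbolic structure $X$ on $S$ along its curves of length less than $\eps$, and let $W$ be a piece other than a pair of pants. Let $\lambda^\pm$ be the foliations of a holomorphic quadratic differential of area one on $X$. There is a $\sigma>0$ such that
$$i(\gamma,\lambda^+)+i(\gamma,\lambda^-)\asymp \sigma\,\ell_X(\gamma)$$
for all curves $\gamma$ interior to $W$. Here $\ell_X$ is hyperbolic length, and the constants depend only on $\eps$ and $N$.
\end{Theorem}

The second alternative below is akin to the long, thick and dominant segments of Rees \cite{Re}.

\begin{Proposition}\label{limits}
Let $b_k$ be a sequence of distinct elements of $G$. After passing to a subsequence, there are elements $g_k\in G$, a pants decomposition $P$ and laminations $\lambda_k^\pm$ with
\begin{equation}\label{ends}
i(\lambda_k^+,\lambda_k^-)=1,\qquad |g_k^{-1}\lambda_k^-|\to0,\qquad |(g_kb_k)^{-1}\lambda_k^+|\to0,
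\end{equation}
such that one of the following holds.
\begin{enumerate}
\item[(I)] $i(\lambda_k^\pm,P)\to0$.
\item[(II)] There is a non empty subsurface $Y$ adapted to $P$ such that $i(\lambda_k^\pm,Q)\to0$ and $\lambda_k^\pm|_Y\to\lambda^\pm\in\ML(Y)$. Moreover there are $h_0,h_1,\ldots\in G$, supported in $Y$, such that the elements $h_s^{-1}h_{s+1}$ lie in a finite set and the pairs $(e^sh_s^{-1}\lambda^+,e^{-s}h_s^{-1}\lambda^-)$ lie in a compact set of binding pairs.
\end{enumerate}
\end{Proposition}
\begin{Proof}
The Teichm\"uller distance from $X_0$ to $b_kX_0$ tends to infinity. Parametrise the geodesic between these points by arc length as $X_k(s)$, in such a way that the distance from $X_k(0)$ to both ends tends to infinity. Among all subsequences and all such choices of origin, take one which maximises the number of curves on $X_k(0)$ whose lengths tend to zero. After applying elements $g_k$ and passing to a subsequence, these curves form a fixed multicurve $\Gamma$, possibly empty. Let $P$ be any pants decomposition containing $\Gamma$.

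Write the foliations of the quadratic differential at time $s$ as $e^s\lambda_k^+$ and $e^{-s}\lambda_k^-$. They have intersection number one, and each has extremal length one on $X_k(s)$. Evaluating at the two ends gives (\ref{ends}).

For fixed $s$, the curves of $\Gamma$ have lengths tending to zero on $X_k(s)$. There is an $\eps>0$, independent of $s$, such that no other curve is shorter than $\eps$ on $X_k(s)$ once $k$ is large in terms of $s$. Indeed, otherwise a diagonal choice of new origins would contradict maximality.

Let $W$ be a component of $S\setminus\Gamma$ other than a pair of pants. By Mumford's compactness theorem there are $h_{s,k}\in G$, supported in $W$, such that
$$\ell_{X_k(s)}(\gamma)\asymp|h_{s,k}^{-1}\gamma|_W$$
for all curves $\gamma$ interior to $W$, with constants independent of $s$ and of large $k$. Changing $g_k$, we may suppose $h_{0,k}=1$. Wolpert's inequality shows that $h_{s,k}^{-1}h_{s+1,k}$ has finitely many possible values, up to twists along $\partial W$, which we can adjust inductively. Along a diagonal subsequence, $h_{s,k}$ is thus eventually equal to some $h_s$, for each integer $s\geq0$, and the $h_s^{-1}h_{s+1}$ lie in a finite set.

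By (\ref{minsky}), $i(\lambda_k^\pm,\Gamma)\to0$ and $|\lambda_k^\pm|_W$ is bounded. So we may suppose that $\lambda_k^\pm|_W\to\lambda_W^\pm\in\ML(W)$. Let $Y$ be the union of those $W$ for which these two limits are not both zero. Then $i(\lambda_k^\pm,Q)\to0$, and if $Y$ is empty we have (I). If $W\subset Y$, theorem \ref{rafi} gives in the limit
$$e^si(\gamma,\lambda_W^+)+e^{-s}i(\gamma,\lambda_W^-)\asymp\sigma_s|h_s^{-1}\gamma|_W,$$
with $\sigma_s>0$ and constants independent of $s$. Hence the pairs
$$\sigma_s^{-1}\big(e^sh_s^{-1}\lambda_W^+,\ e^{-s}h_s^{-1}\lambda_W^-\big)$$
lie in a compact set of binding pairs. Their intersection numbers $\sigma_s^{-2}i(\lambda_W^+,\lambda_W^-)$ are then bounded above and below, so $\sigma_s\asymp1$. Multiplying together the $h_s$ of the components of $Y$, we obtain (II).
\end{Proof}

\section{The Arc Representations}

\subsection{The Quantum Lorentz Group at $q=0$}\label{heuristics}

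This subsection is motivation, and is not used later. The balanced representation of the Quantum Lorentz Group with parameter $p$ is a sum of representations of $SU_q(2)$ of spins $j=0,1,2,\ldots$. Its braiding with a strand of spin $1/2$ couples the spins $j$ and $j+1$ through the four coefficients $\Lambda$ listed in section 3.2.2 of \cite{FM}. After a diagonal change of basis these form the matrix
$$\begin{pmatrix}-\kappa_j&\sqrt{1-\kappa_j^2}\\ \sqrt{1-\kappa_j^2}&\kappa_j\end{pmatrix},\qquad \kappa_j=\frac{q^p+q^{-p}}{q^{j+1}+q^{-j-1}}.$$
The complementary series is $0<p<1$, and the trivial representation splits off at $p=1$, where $\kappa_0=1$. Now let $q\to0$, choosing $p$ so that $\kappa_0=t$ stays fixed. Then $\kappa_j\to0$ for all $j\geq1$.

Think of the representation as sitting at a puncture, and of $j$ as the number of strands caught on that puncture. In the limit, a puncture which has caught nothing lets a strand through with amplitude $t$, and a puncture which has caught something is an ordinary obstacle. We now construct representations with this behaviour directly.

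\subsection{The Inner Product}

Fix $0<t<1$. From now on constants may depend on $t$. Fix also three different punctures $x$, $y$ and $v$, and call the others \emph{soft}. We picture $v$ as the point at infinity of the plane. Let $\A$ be the set of isotopy classes of simple arcs from $x$ to $y$. The group $G$ acts on the vector space $\C[\A]$ by permuting its basis $\{\xi_\mu\}$.

Define a metric on $\A$ by
$$d(\mu,\nu)=\sup_{|\lambda|=1}|i(\mu,\lambda)-i(\nu,\lambda)|.$$
The function $i(\cdot,\lambda)$ is $|\lambda|$-Lipschitz. Since an arc is determined by finitely many integer intersection numbers, every ball of radius $R$ contains at most $C(1+R)^C$ arcs. We call a matrix $(U_{\mu\nu})$ indexed by $\A$ \emph{local} if
$$|U_{\mu\nu}|\leq Ce^{-c\,d(\mu,\nu)}.$$
By the polynomial growth of balls, local matrices have uniformly summable rows and columns, and a product of local matrices is local.

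A \emph{ray system} $\Delta$ consists of disjoint simple arcs, the rays, joining each puncture other than $v$ to $v$. Take the rays and an arc $\mu\in\A$ to be geodesics. Let $M(\mu)$ be the set of soft punctures whose rays meet $\mu$. For $z\in M(\mu)$, the \emph{finger move} $F_z$ takes the crossing nearest to $z$ on its ray, and pushes a short piece of $\mu$ from there along the ray and over $z$. Define
\begin{equation}\label{raybasis}
u_\mu^\Delta=\prod_{z\in M(\mu)}\frac{1-tF_z}{\sqrt{1-t^2}}\ \xi_\mu .
\end{equation}
In such a formula the product is to be expanded, and the finger moves in each term are to be made simultaneously, on the same drawing of $\mu$. They have disjoint supports, so each term is a simple arc. Instead of the geodesic we may use any drawing of $\mu$ which forms no bigon with the soft rays, since minimal position is unique up to isotopy.

A finger move along part of a fixed geodesic arc adds at most $C|\lambda|$ to the intersection with $\lambda$. So every arc $\nu$ which appears in (\ref{raybasis}) satisfies
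\begin{equation}\label{cheap}
i(\nu,\lambda)\leq i(\mu,\lambda)+C|\lambda|,\qquad\lambda\in\ML.
\end{equation}
The opposite inequality can fail, because $\nu$ may shorten a great deal when pulled tight. However, if each of two geodesic arcs is obtained from the other by such moves, then their distance is bounded.

\begin{Theorem}\label{inner}
There is a unique inner product on $\C[\A]$ for which $\{u^\Delta_\mu\}$ is an orthonormal basis for every ray system $\Delta$. Moreover:
\begin{enumerate}
\item It is $G$-invariant, and each $\xi_\mu$ has norm one.
\item For any two ray systems, the matrix $\langle u_\mu^\Delta,u_\nu^{\Delta'}\rangle$ is local.
\item For any two arcs, $\langle\xi_\mu,\xi_\nu\rangle\to1$ as $t\to1$.
\end{enumerate}
\end{Theorem}
\begin{Proof}
Every arc other than $\mu$ in (\ref{raybasis}) has fewer crossings with the soft rays than $\mu$ has. So the $u_\mu^\Delta$ are a basis of $\C[\A]$, and we declare it orthonormal.

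Any two ray systems are related by a sequence of slides of one ray over an adjacent one, these being the effects of the standard braid generators. It suffices to show that a slide $\Delta\to\Delta'$ changes the basis by a local unitary matrix. Nothing changes if the ray of $x$ or $y$ slides. Suppose the ray $\rho$ of a soft puncture $z$ is replaced by $\rho'$. Consider the loop at $v$ around the adjacent ray, and the loop at $v$ around both rays. They bound a bigon $E$ containing the single puncture $z$. The rays $\rho$ and $\rho'$ join $z$ to its two corners, and no other ray enters $E$.

A strand of $\mu\cap E$ with both ends on the same side must enclose $z$. If there are such strands, both $\rho$ and $\rho'$ meet the innermost one first, the two finger moves have the same result, and $u_\mu^\Delta=u_\mu^{\Delta'}$.

Otherwise $\mu\cap E$ consists of $k\geq0$ strands going from side to side, and $z$ lies in one of the $k+1$ gaps. Changing only this gap, we get arcs $\mu_0,\ldots,\mu_k$, where $\mu_j$ crosses $\rho$ exactly $j$ times and $\rho'$ exactly $k-j$ times. None of these drawings has a bigon with a soft ray or a side of $E$. So the factors of (\ref{raybasis}) which belong to the other punctures are the same for all of them. Let $w_j$ be the result of applying those factors to $\mu_j$. Then
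$$u_{\mu_0}^\Delta=w_0,\quad u_{\mu_j}^\Delta=\frac{w_j-tw_{j-1}}{\sqrt{1-t^2}},\qquad\qquad u_{\mu_k}^{\Delta'}=w_k,\quad u_{\mu_j}^{\Delta'}=\frac{w_j-tw_{j+1}}{\sqrt{1-t^2}},$$
for $j>0$ and $j<k$ respectively. Each of the two families is orthonormal exactly when $\langle w_j,w_l\rangle=t^{|j-l|}$ for all $j,l$. Thus the change of basis is a direct sum of unitary blocks, with entries $O(t^{|j-l|})$. The arcs $\mu_j$ and $\mu_{j+1}$ are obtained from one another by finger moves along $\rho$ and $\rho'$, so $d(\mu_j,\mu_{j+1})\leq C$. This proves the first assertion and 2.

The group $G$ permutes the bases, so it preserves the inner product. Any $\mu$ misses the soft rays of some $\Delta$, and then $\xi_\mu=u_\mu^\Delta$. This gives 1.

For 3, fix $\Delta$ and let $\hat u_\nu$ be the vector (\ref{raybasis}) without its denominators. By triangularity $\xi_\mu$ is a finite sum $\sum_\nu c_\nu(t)\hat u_\nu$ with polynomial coefficients. The complement of the soft rays is a disc with the two punctures $x$ and $y$, so exactly one arc $\alpha$ has $M(\alpha)=\emptyset$. For $\nu\neq\alpha$ the norm of $\hat u_\nu$ tends to zero as $t\to 1$, and at $t=1$ the sum of its coefficients in the basis $\{\xi\}$ is zero. Hence $c_\alpha(1)=1$ and $\|\xi_\mu-\xi_\alpha\|\to0$.
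\end{Proof}

\begin{Definition}
The arc representation $\cH=\cH_t(x,y;v)$ is the unitary representation of $G$ on the completion of $\C[\A]$.
\end{Definition}

\subsection{The Basis Attached to a Pants Decomposition}

The constants in theorem \ref{inner} depend on the two ray systems. To deal with high powers of Dehn twists, we need bases which the twists simply permute.

\subsubsection{Scaffolds}\label{scaffolds}

A \emph{hole} is either a puncture other than $v$, or a closed disc which is bounded by a geodesic curve and does not contain $v$. If the hole $D$ contains $n$ punctures, put $t_D=t^n$.

A \emph{scaffold} $\Sigma$ is a family of holes, any two nested or disjoint, which includes all the punctures other than $v$. We require each disc of the family to have exactly two maximal subholes, its \emph{children}. The maximal holes of the family come with disjoint geodesic rays to $v$, which run outside the holes. Every other hole also gets a ray. It lies in the pair of pants between its parent and the two children, and it is the simple geodesic which spirals anticlockwise onto the boundary of the parent. All rays leave their holes orthogonally.

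A scaffold without discs is a ray system. A scaffold with just two maximal holes is the same thing as a pants decomposition.

For $\mu\in\A$, let $M(\mu)$ be the set of holes which miss $\mu$ and its endpoints, and whose rays meet $\mu$. For $D\in M(\mu)$, the finger move $F_D$ pushes the first crossing on the ray over the whole of $D$. These moves again have disjoint supports, and we define
\begin{equation}\label{basis}
u_\mu^\Sigma=\prod_{D\in M(\mu)}\frac{1-t_DF_D}{\sqrt{1-t_D^2}}\ \xi_\mu .
\end{equation}

Let us describe the moves in the pair of pants $\Pi$ between a disc and its children. There are none unless $\mu$ meets $\Pi$ and misses a child. In that case there are four possibilities.
\begin{enumerate}
\item[(a)] Just one child $D$ misses $\mu$, and some strand of $\mu\cap\Pi$ has both ends on the same boundary curve. Such strands are nested around $D$. The move $F_D$ pushes the innermost one, which can then be retracted through that curve.
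\item[(b)] Just one child $D$ misses $\mu$, and all the strands join the other two boundary components. Then $F_D$ takes $D$ to the next gap between strands, going anticlockwise. The result is still in minimal position with all the curves of $\Sigma$.
\item[(c)] Both children miss $\mu$, and there are at least two strands. They all separate the children. The two moves push the two extreme strands, each of which can then be retracted through the outer boundary.
\item[(d)] Both children $D_1,D_2$ miss $\mu$, and there is one strand. With its ends fixed, the possible strands give a sequence of arcs $\beta_j$, $j\in\Z$, consecutive ones differing by a half twist. Either of the moves $F_1,F_2$ alone makes the strand go round both children, and $F_1\beta_j=F_2\beta_{j\pm1}$. Two disjoint fingers, one to each child, give $\beta_{j-1}$ or $\beta_{j+1}$, according to the order of their feet along the strand. For the spiralling rays this sign does not depend on $j$.
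\end{enumerate}
In case (d) write $t_1,t_2$ for the weights of the children. Since $t_1t_2<1$, we can solve $c_1+t_1t_2c_2=t_1$ and $c_2+t_1t_2c_1=t_2$. Then
\begin{equation}\label{eta}
(1-t_1F_1)(1-t_2F_2)\xi_{\beta_j}=\eta_j+t_1t_2\,\eta_{j\pm1},\qquad \eta_j=(1-c_1F_1-c_2F_2)\xi_{\beta_j}.
\end{equation}
For a pants decomposition there is also the pair of pants containing $v$, in which only case (a) can occur.

This description is topological, so $gu_\mu^\Sigma=u_{g\mu}^{g\Sigma}$ for $g\in G$. It also shows that each move along a spiralling ray can be made instead along one of the six simple orthogeodesics of $\Pi$. In case (b) we use the one from $D$ to itself, and in the other cases one which joins different boundary components. Hence (\ref{cheap}) holds for all the arcs $\nu$ in (\ref{basis}), with $C$ depending on $\Sigma$. For the same reason $d(\beta_j,\beta_{j+1})\leq C$ in case (d).

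\subsubsection{Merging Two Holes}

Let $\Sigma$ have at least three maximal holes, and let $D_1$ and $D_2$ be two of them whose rays are adjacent at $v$. Let $E$ be the geodesic monogon with vertex $v$ which encloses just these two holes and their rays. Let $D\subset E$ be the disc with children $D_1$ and $D_2$. We obtain a scaffold $\Sigma'$ by adding $D$, with its ray in $E$. Every pants decomposition arises from some ray system by a sequence of such mergers.

\begin{Lemma}\label{merge}
If the vectors $u_\mu^\Sigma$ are orthonormal, then so are the vectors $u_\mu^{\Sigma'}$, and these are expressed in terms of the former by a local matrix.
\end{Lemma}
\begin{Proof}
We call the rays, moves and vectors of $\Sigma$ old, and those of $\Sigma'$ new.

Let $T$ be the Dehn twist along $\partial D$, in the direction for which the rays of $D_1$ and $D_2$ in $T^j\Sigma$ converge to the spiralling rays as $j\to\infty$. If $\mu$ meets $D$, then $u_\mu^{\Sigma'}=u_\mu^{T^j\Sigma}$ for all large $j$. So the new vectors of the arcs which meet $D$ are orthonormal. Suppose that some arcs miss $D$. Then $x,y\notin D$, so an arc which meets $D$ crosses $\partial D$ and has an infinite $T$-orbit. The translates of its new vector under powers of $T$ are orthonormal. This vector is therefore orthogonal to every $T$-invariant vector, and in particular to the new vectors of the arcs which miss $D$. It remains to prove that the latter are orthonormal, and to prove locality.

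Say that a vector is \emph{localised at} $\mu$ if it is a combination of the $u_\nu^\Sigma$ with coefficients $O(e^{-c\,d(\mu,\nu)})$, the constants being independent of $\mu$. All the arcs $\nu$ which we compare with $\mu$ will be drawn so as to agree with $\mu$ outside $E\setminus(D_1\cup D_2)$. We write $w(\nu)$ for the result of applying to such a drawing the factors of $u_\mu^\Sigma$ which belong to holes other than $D_1$ and $D_2$. If the drawing has no bigons with $\partial E$, $\partial D_1$ or $\partial D_2$, these are also the corresponding factors for $\nu$.

\smallskip
\emph{Case 1: both children meet $\mu$, or $\mu\subset D$.} The old and new vectors are equal. Indeed, either the children contribute no move, or we are in case (a) with the nested strands based on the other child, and both rays meet the innermost strand first.

\smallskip
\emph{Case 2: $\mu$ crosses $\partial D$ and just one child, say $D_1$, misses $\mu$.} Consider the annulus $E\setminus D_2$, in which $D_1$ is regarded as a marked point. If some strand cuts off a disc containing $D_1$ and not the corner $v$, both moves push the innermost such strand, and the two vectors are equal.

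Otherwise there are some strands from $\partial E$ to $D_2$, and possibly some strands which cut off the corner $v$. Lift them to the universal cover of the annulus. The complementary regions are the vertices of a tree. It consists of a line with finite segments attached periodically, and the segments end at the lifts of $v$. Fix a lift of $D_1$, and let $o$ be the region where its old ray ends. Moving this lift into the region $r$ gives an arc $\mu_r$, drawn without bigons.

The new move takes $r$ one step towards a fixed end $\omega$ of the line, by (a) and (b). The old move takes $r$ one step towards $o$, and is absent if $r=o$. This is clear if $r$ is on the line or on the segment ending at $o$, for then the path in the tree is realised by an embedded ray. If $r$ is on another segment, the old ray cannot start away from the line: in minimal position it would then have to continue straight to the lift of $v$ at the end of that segment.

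So the old and new vectors agree unless $r$ lies on the path $o=r_0,r_1,r_2,\ldots$ from $o$ to $\omega$. Put $w_j=w(\mu_{r_j})$. Up to normalising factors, the old vectors along this path are $w_0$ and $w_j-t_1w_{j-1}$, and the new ones are $w_j-t_1w_{j+1}$. Consecutive arcs on the path are obtained from one another by an old and a new move, so they are at bounded distance. Since
$$w_j=t_1^jw_0+\sum_{l=1}^jt_1^{j-l}(w_l-t_1w_{l-1}),$$
the vector $w_j$ is localised at $\mu_{r_j}$, and hence so is the new vector.

\smallskip
\emph{Case 3: both children miss $\mu$.} Then $\mu\cap E$ consists of $n$ strands. Some number $k$ of them separate $D_1$ from $D_2$, and the rest separate both from $v$. If $n=0$ the two vectors are equal, so let $n\geq1$.

Let $\nu$ be the drawing with the same endpoints on $\partial E$ in which all $n$ strands separate both children from $v$. Obtain $\nu_{ab}$ from it by pushing the first $a$ strands on the old ray of $D_1$ over $D_1$, and the first $b$ strands on the old ray of $D_2$ over $D_2$. Put $w_{ab}=w(\nu_{ab})$, and $w_{ab}=0$ if an index exceeds $n$. When $\min(a,b)=0$ the drawing $\nu_{ab}$ is in minimal position, and its old vector is the normalisation of
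$$\hat u_{ab}=w_{ab}-t_1w_{a+1,b}-t_2w_{a,b+1}+t_1t_2w_{a+1,b+1}.$$
Here $\|\hat u_{ab}\|^2$ is the product of a factor $1-t_1^2$ if $a<n$ and a factor $1-t_2^2$ if $b<n$. Telescoping gives
$$z_a:=w_{a0}-t_2w_{a1}=\sum_{j=a}^nt_1^{j-a}\hat u_{j0},\qquad z_b':=w_{0b}-t_1w_{1b}=\sum_{j=b}^nt_2^{j-b}\hat u_{0j}.$$
Thus $\|z_a\|^2=1-t_2^2$ and $\|z_b'\|^2=1-t_1^2$. We pass from $\nu_{a0}$ to $\nu_{a+1,0}$ by an old move and back by a new one, so these arcs are at bounded distance. Hence $z_a$ is localised at $\nu_{a0}$, and similarly $z_b'$ at $\nu_{0b}$. There are now three possibilities.

If $k=0$, then $\mu=\nu_{00}$ misses $D$. The numerator of its new vector is
$$w_{00}-t_1t_2w_{11}=z_0+t_2z_1',$$
which is localised at $\mu$ and has squared norm $1-t_1^2t_2^2=1-t_D^2$. The arc $\mu$ can be recovered from each $\nu_{ab}$ with $\min(a,b)=0$. So different arcs which miss $D$ involve disjoint sets of old vectors, and their new vectors are orthonormal.

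If $k\geq2$ and both old rays meet a separating strand, then each meets first the one adjacent to its hole, and the old and new vectors are equal. If the old ray of $D_1$, say, meets none, then $\mu=\nu_{k0}$. The numerator of its new vector is $z_k-t_1z_{k-1}$, which is localised at $\mu$.

If $k=1$, then $\mu$ is one of the arcs $\beta_j$ of case (d). Number them so that $\beta_0=\nu_{01}$ and $\beta_1=\nu_{10}$, and include the factors $w(\cdot)$ in the vectors $\eta_j$ of (\ref{eta}). We have
$$\eta_1+t_1t_2\eta_0=z_1-t_1z_0,\qquad \eta_0+t_1t_2\eta_1=z_1'-t_2z_0',$$
so $\eta_0$ and $\eta_1$ are localised at $\beta_0$. For the other values of $j$, both old rays meet the separating strand, and the double old move lowers the number of crossings with them. So the numerator of the old vector of $\beta_j$ is $\eta_j+t_1t_2\eta_{j-1}$ if $j\geq2$, and $\eta_j+t_1t_2\eta_{j+1}$ if $j\leq-1$. Summing a geometric series, we see that every $\eta_j$ is localised at $\beta_j$. By (\ref{eta}), so is the new vector.
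\end{Proof}

\subsubsection{A Triangular Basis}

Let $P$ be a pants decomposition. Modify the product (\ref{basis}) for $u_\mu^P$ as follows: omit the denominators, omit the factors of type (b), and replace each pair of factors of type (d) by $1-c_1F_1-c_2F_2$. Call the result $p_\mu$.

The vector $p_\mu-\xi_\mu$ is a sum of boundedly many terms with bounded coefficients. No term increases the intersection with any curve of $P$. Every pair of pants in which a term differs from $\mu$ has a boundary curve with which the intersection strictly decreases.

\begin{Theorem}\label{pants}
For every pants decomposition $P$, the vectors $u_\mu^P$ are an orthonormal basis of $\cH$, and $gu_\mu^P=u_{g\mu}^{gP}$. Moreover:
\begin{enumerate}
\item For any two pants decompositions, the matrix $\langle u_\mu^P,u_\nu^{P'}\rangle$ is local.
\item We have $\|\sum a_\mu p_\mu\|\asymp\|a\|_{\ell^2}$. Each $p_\mu$ lies in the closed span of the $u_\nu^P$ for which $i(\nu,\delta)=i(\mu,\delta)$ for all $\delta\in P$.
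\item Let $Q\subset P$ and $m\geq0$. As $\mu$ ranges over the arcs with $i(\mu,Q)\leq m$, the vectors $\xi_\mu$ and the vectors $u_\mu^P$ have the same closed span.
\end{enumerate}
\end{Theorem}
\begin{Proof}
By lemma \ref{merge}, the $u_\mu^P$ are orthonormal, and are obtained from the basis of a ray system by a local matrix. Together with theorem \ref{inner}, this gives 1.

Fix the intersection numbers with all the curves of $P$, and let $\A'$ be the corresponding set of arcs. Each pair of pants is of the same type for all $\mu\in\A'$. The move in a pair of pants $\Pi$ of type (b), or the double move in one of type (d), is a permutation $\theta_\Pi$ of $\A'$. These permutations commute. By (\ref{eta}), the family $(u_\mu^P)_{\mu\in\A'}$ is obtained from $(p_\mu)_{\mu\in\A'}$, up to a normalising constant, by applying to the index the product of the operators $1-t_D\theta_\Pi$ and $1+t_1t_2\theta_\Pi$. Each of these is inverted by a geometric series of ratio at most $t$, and the $p_\mu$ have bounded norms. This proves 2.

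By induction on $i(\mu,P)$, each $\xi_\mu$ is a finite combination of vectors $p_\nu$ with $i(\nu,\delta)\leq i(\mu,\delta)$ for all $\delta\in P$. With 2, this gives 3 and the completeness of the $u_\mu^P$.
\end{Proof}

\section{Decay of the Matrix Coefficients}

\subsection{An Exponential Estimate}

Our first estimate says that if an arc has small intersection with a lamination, then so do the arcs which carry its expansion in the basis $u^P$. It is essential that the constants do not depend on $P$.

\begin{Proposition}\label{concentration}
There are constants $C,\kappa>0$ such that, for every pants decomposition $P$, every $\lambda\in\ML$, every $R>i(\lambda,P)$ and every $\alpha\in\A$,
$$\sum_{\mu\in\A}|\langle\xi_\alpha,u_\mu^P\rangle|^2\exp\left(2\kappa\,\frac{i(\mu,\lambda)-i(\alpha,\lambda)}{R}\right)\leq C.$$
\end{Proposition}
\begin{Proof}
By homogeneity, the density of weighted curves and Fatou's lemma, we may suppose that $\lambda$ is a curve $\gamma$. Applying lemma \ref{halving} repeatedly, we find pants decompositions $P=P_0,P_1,\ldots,P_l$ with $i(\gamma,P_j)\leq2^{-j}R$ and $\gamma\in P_l$. Given $\Lambda>0$, let
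$$f(\mu)=\kappa\min\{i(\mu,\gamma),\Lambda\}/R,$$
and let $V_j$ be the bounded invertible operator which multiplies $u_\mu^{P_j}$ by $e^{f(\mu)}$.

Between the bases of $P_{j+1}$ and $P_j$, the operator $V_jV_{j+1}^{-1}-1$ has the matrix
$$\langle u_\nu^{P_{j+1}},u_\mu^{P_j}\rangle\,\big(e^{f(\mu)-f(\nu)}-1\big).$$
Translate by the element $g$ of lemma \ref{halving}. The first factor becomes one of finitely many local matrices, and $f$ becomes a function with Lipschitz constant at most $\kappa|g\gamma|/R\leq C\kappa2^{-j}$. If $\kappa$ is small enough, the translated entries are therefore bounded by $C2^{-j}e^{-c\,d(\mu,\nu)}$. Schur's test gives $\|V_jV_{j+1}^{-1}\|\leq1+C2^{-j}$, and so $\|V_0V_l^{-1}\|\leq C$.

By theorem \ref{pants}, 3, with $Q=\{\gamma\}$, the expansion of $\xi_\alpha$ in the basis of $P_l$ involves only arcs with $i(\mu,\gamma)\leq i(\alpha,\gamma)$. Hence
$$\|V_0\xi_\alpha\|\leq C\|V_l\xi_\alpha\|\leq Ce^{\kappa\, i(\alpha,\gamma)/R}.$$
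Now let $\Lambda\to\infty$.
\end{Proof}

\subsection{A Polynomial Estimate}

Let $Y$ be a subsurface adapted to $P$, and recall that $Q=P\setminus P_Y$. Define $\zeta_\mu$ to be the component of $\xi_\mu$ orthogonal to all the $\xi_\nu$ with $i(\nu,Q)<i(\mu,Q)$. This depends only on $Q$, so
$$h\zeta_\mu=\zeta_{h\mu}\quad\text{if $h\in G$ is supported in $Y$.}$$
When $Y=S$ we simply have $\zeta_\mu=\xi_\mu$.

By theorem \ref{pants}, both $u_\mu^P$ and $p_\mu$ are orthogonal to the $\xi_\nu$ with $i(\nu,Q)<i(\mu,Q)$. Therefore their defining expansions remain true if we delete those terms and replace each remaining $\xi_\nu$ by $\zeta_\nu$.

\begin{Proposition}\label{independence}
There is a constant $C$, depending on $P$ and $Y$, such that for every $R\geq2$ and every finitely supported function $a$ on $\{\mu\in\A:|\mu|_Y\leq R\}$,
$$R^{-C}\|a\|_{\ell^2}\leq\Big\|\sum_\mu a_\mu\zeta_\mu\Big\|\leq R^C\|a\|_{\ell^2}.$$
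\end{Proposition}
\begin{Proof}
Write $p_\mu=\sum_\nu A_{\mu\nu}\zeta_\nu$ as just explained, so that $A_{\mu\mu}=1$. Write $\mu\to\nu$ if $\nu\neq\mu$ and $A_{\mu\nu}\neq0$. In that case $\mu$ and $\nu$ have the same intersection with each curve of $Q$. So $\nu$ is obtained from $\mu$ by finger moves in pairs of pants of $Y$ only. We have
$$i(\nu,P_Y)<i(\mu,P_Y),\qquad |\nu|_Y\leq|\mu|_Y+C,$$
the second by (\ref{cheap}).

We claim that the Dehn--Thurston coordinates of $\mu$ and $\nu$ differ by at most $C(1+|\mu|_Y)$. The $Y$-coordinates of both arcs obey this bound, and the coordinates outside $Y$ do not change. There remain the twists along $\partial Y$. Their changes depend only on $\mu|_Y$ and on the moves. So we can compute them in $\widetilde Y$, by making the same moves on one half of the double of $\hat\mu|_Y$. This multicurve has length $O(1+|\mu|_Y)$ both before and after the moves, and its twist coordinates satisfy the same bound. The claim follows.

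A chain $\mu\to\nu\to\cdots$ which starts at an arc with $|\mu|_Y\leq R$ has at most $CR$ steps. Along it $|\cdot|_Y$ stays below $CR$, so the coordinates change in total by at most $CR^2$. Let $Z$ be the set of all arcs on such chains, including their starting points. The restriction of $A$ to $Z$ is unipotent. Both it and its inverse have at most $R^C$ non zero entries in each row and each column, since arcs are determined by their integer coordinates. The entries of $A$ are bounded. The entries of $A^{-1}$ are the coefficients of the vectors $\zeta_\mu$, which have norm at most one, in terms of the $p_\nu$; so they are bounded too, by theorem \ref{pants}, 2. Hence $A$ and $A^{-1}$ have norm at most $R^C$ on $\ell^2(Z)$. The result follows from theorem \ref{pants}, 2, because $\sum a_\mu\zeta_\mu=\sum(aA^{-1})_\nu\, p_\nu$.
\end{Proof}

\subsection{The Coefficients Vanish at Infinity}

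A single coefficient $\langle g\xi_\alpha,\xi_\alpha\rangle$ cannot vanish at infinity, since $\alpha$ has an infinite stabiliser. We therefore use all pairs of endpoints. For each pair $\{x,y\}$ of different punctures choose a third puncture $v$ and a simple arc $\alpha_{xy}$ from $x$ to $y$. Define
$$\phi_t(g)=\prod_{\{x,y\}}\big\langle g\,\xi_{\alpha_{xy}},\xi_{\alpha_{xy}}\big\rangle_{\cH_t(x,y;v)},\qquad g\in G.$$

\begin{Theorem}\label{decay}
For every $0<t<1$, the function $\phi_t$ vanishes at infinity on $G$.
\end{Theorem}
\begin{Proof}
Let $b_k$ be distinct elements of $G$. Each factor of $\phi_t$ has modulus at most one, so it is enough to find a subsequence along which one factor of $\phi_t(b_k)$ tends to zero. Apply proposition \ref{limits}. For a pair $\{x,y\}$ to be chosen, put
$$\alpha_k=g_k\alpha_{xy},\qquad\beta_k=g_kb_k\alpha_{xy}.$$
The factor in question is $\langle\xi_{\beta_k},\xi_{\alpha_k}\rangle$. By (\ref{ends}),
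\begin{equation}\label{small}
i(\alpha_k,\lambda_k^-)\to0,\qquad i(\beta_k,\lambda_k^+)\to0.
\end{equation}

Suppose that (I) holds. By lemma \ref{far} we can choose $\{x,y\}$ so that, along a subsequence, every $\mu\in\A$ has $i(\mu,\lambda_k^-)\geq1/(2N)$ or $i(\mu,\lambda_k^+)\geq1/(2N)$. Expand in the basis of $P$, and apply proposition \ref{concentration} with numbers $R=R_k\to0$. The part of $\xi_{\alpha_k}$ on arcs of the first kind tends to zero, and so does the part of $\xi_{\beta_k}$ on arcs of the second kind. Hence $\langle\xi_{\beta_k},\xi_{\alpha_k}\rangle\to0$.

Suppose from now on that (II) holds. Choose $x$ and $y$ on opposite sides of a curve of $\mathcal C$. Then $|\mu|_Y\geq1$ for every $\mu\in\A$. For integers $s\geq0$ put $P_s=h_sP$ and
$$L_s^\pm(\mu)=e^{\pm s}\,i(\mu,\lambda^\pm),\qquad L_s=L_s^++L_s^-.$$
The functions $L_s^\pm\circ h_s$ are uniformly Lipschitz, and (\ref{bind}) gives
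\begin{equation}\label{lower}
L_s(\mu)\asymp|h_s^{-1}\mu|_Y\geq1.
\end{equation}
Fix a large number $K$. The constants below do not depend on $K$, $s$ or $k$, but the estimates at time $s$ hold only once $k$ is large in terms of $s$. We write $\eps=e^{-cK}$, with $c$ small enough for all of them. Let $\chi_s$ be the orthogonal projection onto the closed span of the $u_\mu^{P_s}$ with $L_s(\mu)\leq K$, and put
$$\psi_s=\chi_s\,\xi_{\alpha_k}.$$

\smallskip
\emph{Step 1: the inner product is carried by $\psi_s$.} Since $P_s=Q\cup h_sP_Y$, condition (II) gives $i(e^{\pm s}\lambda_k^\pm,P_s)\leq C$ for large $k$. Lemma \ref{restrict} gives, for large $k$ and all $\mu$,
$$i(\mu,e^{\pm s}\lambda_k^\pm)\geq L_s^\pm(\mu)-\tfrac18L_s(\mu).$$
The right hand side is at least $K/8$ on the set
$$\mathcal U_s^\pm=\{\mu:\ L_s(\mu)>K,\ L_s^\pm(\mu)\geq\tfrac14L_s(\mu)\}.$$
Expand in the basis of $P_s$. By proposition \ref{concentration} and (\ref{small}), the part of $\xi_{\alpha_k}$ on $\mathcal U_s^-$ and the part of $\xi_{\beta_k}$ on $\mathcal U_s^+$ have norm at most $C\eps$. These two sets cover $\{L_s>K\}$. Therefore
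\begin{equation}\label{step1}
|\langle\xi_{\beta_k},\xi_{\alpha_k}\rangle|\leq\|\psi_s\|+C\eps .
\end{equation}

\smallskip
\emph{Step 2: $\psi_s$ is almost constant on some interval.} If $L_s(\mu)>K$ and $\mu\notin\mathcal U_s^-$, then
$$L_{s+1}(\mu)\geq e\,L_s^+(\mu)>\tfrac34eK>2K.$$
After translation by $h_s^{-1}$, the change of basis from $P_s$ to $P_{s+1}$ is one of finitely many local matrices, and $L_{s+1}$ is uniformly Lipschitz. So $\chi_{s+1}$ has norm at most $C\eps$ on the span of the $u_\mu^{P_s}$ with $L_{s+1}(\mu)>2K$. With the estimate on $\mathcal U_s^-$, this gives $\|\chi_{s+1}(\xi_{\alpha_k}-\psi_s)\|\leq C\eps$, that is
$$\|\psi_{s+1}-\chi_{s+1}\psi_s\|\leq C\eps.$$
By Pythagoras' theorem,
\begin{equation}\label{flux}
\|\psi_s-\psi_{s+1}\|^2\leq\|\psi_s\|^2-\|\psi_{s+1}\|^2+C\eps.
\end{equation}
Let $l=2\lceil2\log K\rceil$, and take $k$ so large that all these estimates hold for $0\leq s\leq l\lceil1/\eps\rceil$. Divide this range into $\lceil1/\eps\rceil$ intervals of length $l$. Since $0\leq\|\psi_s\|\leq1$, one of them, say $[s,s+l]$, has $\|\psi_s\|^2-\|\psi_{s+l}\|^2\leq\eps$. Summing (\ref{flux}) over it and using the Cauchy--Schwarz inequality, we get
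\begin{equation}\label{step2}
\|\psi_s-\psi_{s+l}\|\leq Cl\sqrt\eps .
\end{equation}

\smallskip
\emph{Step 3: $\psi_s$ is small.} Let $Z_s=\{\nu:L_s(\nu)\leq2K\}$. Apply (\ref{cheap}) to the basis of $P$ and translate by $h_s$. We see that each $u_\mu^{P_s}$ with $L_s(\mu)\leq K$ is a finite combination of vectors $\zeta_\nu$ with $L_s(\nu)\leq K+C$. So, $K$ being large, $\psi_s$ lies in the closed span of $\{\zeta_\nu:\nu\in Z_s\}$. Likewise $\psi_{s+l}$ lies in the closed span of $\{\zeta_\nu:\nu\in Z_{s+l}\}$.

The sets $Z_s$ and $Z_{s+l}$ are disjoint. Indeed an arc $\nu$ in both would have
$$L_{s+l/2}(\nu)=e^{-l/2}\big(L_{s+l}^+(\nu)+L_s^-(\nu)\big)\leq4Ke^{-l/2}\leq4/K,$$
contradicting (\ref{lower}). On their union we have $L_s\leq2Ke^l$, and so $|h_s^{-1}\nu|_Y\leq CK^5$. Let $a$ and $a'$ be finitely supported functions on $Z_s$ and $Z_{s+l}$. Proposition \ref{independence}, translated by $h_s$, gives
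$$\Big\|\sum a_\nu\zeta_\nu\Big\|\leq K^C\|a\|_{\ell^2}\leq K^C\|a-a'\|_{\ell^2}\leq K^{2C}\Big\|\sum a_\nu\zeta_\nu-\sum a'_\nu\zeta_\nu\Big\|.$$
Passing to the limit, $\|\psi_s\|\leq K^{2C}\|\psi_s-\psi_{s+l}\|$.

\smallskip
Combining this with (\ref{step1}) and (\ref{step2}), we obtain
$$\limsup_{k\to\infty}|\langle\xi_{\beta_k},\xi_{\alpha_k}\rangle|\leq K^Ce^{-cK}$$
for all large $K$. Letting $K\to\infty$ finishes the proof.
\end{Proof}

\subsection{The Haagerup Property for Braid Groups}

\begin{Theorem}\label{main}
For every $n$, the braid group $B_n$ and the mapping class group of the sphere with $n$ punctures have the Haagerup property.
\end{Theorem}
\begin{Proof}
Let $N\geq4$. The functions $\phi_t$ on $G$ are positive definite, with $\phi_t(1)=1$. They vanish at infinity by theorem \ref{decay}, and they tend pointwise to $1$ as $t\to1$ by theorem \ref{inner}, 3. So $G$ has the Haagerup property. It has finite index in the mapping class group of $S$. The pure braid group on $N-1$ strands is isomorphic to $G\times\Z$, see \cite{FaM}, chapter 9, and it has finite index in $B_{N-1}$. The result follows from \ref{haagerup}, the remaining groups being finite or cyclic.
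\end{Proof}

\begin{Corollary}\label{others}
The following groups have the Haagerup property:
\begin{enumerate}
\item the mapping class group of the closed orientable surface of genus two, and the hyperelliptic mapping class group in every genus $g\geq 2$;
\item the automorphism group of the free group of rank two;
\item the Artin groups of types $B_n$, $\tilde A_n$ and $\tilde C_n$.
\end{enumerate}
\end{Corollary}
\begin{Proof}
The hyperelliptic group of genus $g$ maps onto the mapping class group of the sphere with $2g+2$ punctures, with kernel of order two, and for $g=2$ it is the whole mapping class group \cite{BH}. The group $\mathrm{Aut}(F_2)$ contains the quotient of $B_4$ by its centre with index two \cite{DFG}, and this quotient lies in the mapping class group of the sphere with five punctures. The Artin groups of type $B$ are subgroups of braid groups, and those of types $\tilde A$ and $\tilde C$ are subgroups of mapping class groups of punctured spheres \cite{CC}.
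\end{Proof}

The general theory of the Haagerup property \cite{CDH,HK} now gives the following. For the braid groups the last assertion was already known, see \cite{Sc}.

\begin{Corollary}
Each group in theorem \ref{main} and corollary \ref{others} has metrically proper isometric actions on a median space and, for every $1\leq p<\infty$, by affine maps on an $L^p$ space. Each satisfies the Baum--Connes conjecture with coefficients.
\end{Corollary}

\end{document}
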